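\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{ithm}{Theorem 1}
\newtheorem*{jthm}{Theorem 2}
\newtheorem*{hthm}{Theorem 3}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\Bp}{B^+_{\mathrm{dR}}}
\newcommand{\DdR}{D_{\mathrm{dR}}}
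\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\loc}{\mathrm{loc}_p}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\cha}{\mathrm{char}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\hot}{\widehat{\otimes}}
\newcommand{\rb}{\overline{\rho}}

\begin{document}
\title[Iwasawa Main Conjecture in arbitrary slope]{Iwasawa Main Conjecture for $p$-adic families of elliptic modular cuspforms of arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the two-variable Iwasawa theory of Hida families and Coleman families to cuspforms of arbitrary slope, including those which are supercuspidal at $p$. The eigencurve is replaced by the surface in the Galois deformation space on which one Sen weight vanishes. On this surface we construct a $p$-adic $L$-function and a torsion Selmer sheaf. We prove one inclusion of the Main Conjecture relating them, and we prove the equality when Kato's conjecture holds for one form on the same component of the deformation space. As an application we obtain the rank part of a $p$-adic Birch and Swinnerton-Dyer conjecture in analytic rank at most one, without restriction on the reduction type at $p$.
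\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to remove the hypothesis of finite slope from the Iwasawa Main Conjecture with $p$-adic $L$-function for families of elliptic cuspforms.

For a Hida family, the Main Conjecture compares a two-variable $p$-adic $L$-function with a torsion Selmer module. For a Coleman family, Ochiai \cite{Oc} studied a two-variable $p$-adic $L$-function and an Euler system, and obtained one inclusion of the Main Conjecture in Kato's formulation. Torsion Selmer modules in finite slope are provided by the theory of Pottharst \cite{Po}; see also Benois--B\"uy\"ukboduk \cite{BB}. These theories use a triangulation of the Galois representation at $p$.

Kato's formulation involves no $p$-adic $L$-function, and it has been taken much further. Nakamura \cite{Na} and Colmez--Wang \cite{CW} constructed the Beilinson--Kato Euler system over the universal deformation ring. Fouquet--Wan \cite{FW} and Castella--Liu--Wan \cite{CLW} proved Kato's conjecture in many non-ordinary cases. However, as Nakamura points out in the introduction of \cite{Na}, suitable $p$-adic $L$-functions and Selmer groups have been missing when the slope is infinite. The closest earlier work that we know is that of Rodrigues Jacinto \cite{RJ}. He attaches to a single de Rham representation an analytic function on an open subset of the weight space, which interpolates the sufficiently ramified twists.

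Our starting point is that the dual exponential map can be interpolated without a triangulation. It suffices that one Sen weight stays constant. We therefore work on the locus $\fS$ of the deformation space where $0$ is a Sen weight, which we call the \emph{Sen family}. It is a rigid analytic surface. It contains every newform of the relevant weights which lifts the given residual representation, whatever its local component at $p$.

We fix a prime $p\geq 7$, an integer $r\geq 1$ and an odd residual representation $\rb$ satisfying the conditions (Im) and (Loc) of \S\ref{sec:cuspform}. They hold, for example, if the image of $\rb$ contains $SL_2(\mathbb{F}_p)$ and $\rb$ is absolutely irreducible at $p$. The remaining notation is introduced in the text.

\begin{ithm}[Theorem \ref{thm:L} and Theorem \ref{thm:twist}]
There is an analytic $p$-adic $L$-function $L_p(\Xi)$, a section of a line bundle on $\fS$, which interpolates the critical values $L_\Sigma(f,r)$ of all newforms $f$ of weight $>r$ lifting $\rb$. It is characterized by this property, and it is non-zero on every irreducible component of $\fS$. A component which contains $f$ contains the twists of $f$ by all characters of $p$-power order and $p$-power conductor.
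\end{ithm}

Thus the cyclotomic twists of a supercuspidal form are interpolated by one analytic function on one irreducible space. They form an orbit under a group of covering transformations of that space.

\begin{jthm}[Theorem \ref{thm:selmer} and Theorem \ref{thm:IMC}]
There is a coherent torsion sheaf $\mathcal{X}$ on $\fS$ which interpolates Selmer groups. On the normalization $Y$ of any irreducible component of $\fS$, we have
$$(L_p(\Xi))\subset \cha_Y(\mathcal{X}).$$
This is an equality if Kato's conjecture holds for one newform on the component of the deformation space under $Y$.
\end{jthm}

\begin{hthm}[Theorem \ref{thm:order} and Corollary \ref{cor:elliptic}]
Let $f$ be a newform of weight $2r$ and trivial character lifting $\rb$. Then
$$\ord_{x_f}L_p(\Xi)\geq \dim H^1_f(\Q,V_f).$$
If $L(f,r)=0$ and the Beilinson--Kato class of $f$ is non-zero at $p$, the order is exactly one. If $f$ corresponds to an elliptic curve $A$ of analytic rank at most one and Kato's conjecture holds for $f$, then
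$$\ord_{x_f}L_p(\Xi)=\mathrm{rank}\,A(\Q).$$
\end{hthm}

Theorem 3 allows additive, potentially supersingular reduction at $p$. It does not assume the non-degeneracy of a $p$-adic height. The derivative is computed instead by the obstruction for a first-order deformation to be de Rham.

We point out two limitations. First, we do not prove Kato's conjecture for any new residual representation. It is an input for the equality in Theorem 2 and for the last assertion of Theorem 3; the other assertions do not depend on it. Second, the two variables of $\fS$ are not the weight and the cyclotomic variable. In particular, Theorem 3 says nothing about the cyclotomic derivative at an ordinary prime.

\section{Iwasawa Main Conjecture for a cuspform (Review)}\label{sec:cuspform}

We fix embeddings of $\overline{\Q}$ into $\mathbb{C}$ and $\overline{\Q}_p$. Frobenius elements are geometric. The cyclotomic character $\chi$ has Sen weight $1$, and $\omega$ denotes its Teichm\"uller part. Let $\Gamma=\mathrm{Gal}(\Q_\infty/\Q)\cong 1+p\Zp$ be the Galois group of the cyclotomic $\Zp$-extension and $\gamma$ a generator. Let $\Lambda^\sharp$ be $\Zp[[\Gamma]]$ with the Galois action for which Shapiro's lemma gives Iwasawa cohomology.

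Let $\Sigma\ni p$ be a finite set of primes, and $G_\Sigma$ the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$. We fix an odd representation $\rb:G_\Sigma\to GL_2(\mathbb{F})$ over a finite field of characteristic $p$ and put $\overline{T}=\rb^{\,*}(1-r)$. Throughout the paper we assume:
\begin{enumerate}
\item[\bf (Im)] The image of $\rb$ contains $SL_2(\mathbb{F}_p)$.
\item[\bf (Loc)] The restriction $\rb|_{G_{\Qp}}$ has only scalar endomorphisms, and its semisimplification is not a twist of $1\oplus 1$ or $1\oplus\omega$. Moreover $H^0(\Qp,\overline{T})=H^2(\Qp,\overline{T})=0$.
\end{enumerate}

\subsection{Iwasawa cohomology}
Let $\rho$ be a deformation of $\rb$ to the ring of integers $\OO'$ of a $p$-adic field. Put $T=\rho^*(1-r)$, $\Lambda=\OO'[[\Gamma]]$ and
$$\HH^i(T)=H^i(G_\Sigma,T\otimes\Lambda^\sharp),\qquad \HH^2_\ell(T)=H^2(\Q_\ell,T\otimes\Lambda^\sharp).$$
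By (Loc), we have $\HH^2_p(T)=0$. Since $\rb$ is irreducible over $\Q_\infty$, Poitou--Tate duality gives an exact sequence, which defines $\HH^2_0(T)$:
\begin{equation}\label{eq:PT}
0\longrightarrow \HH^2_0(T)\longrightarrow \HH^2(T)\longrightarrow\bigoplus_{\ell\in\Sigma\setminus\{p\}}\HH^2_\ell(T)\longrightarrow 0 .
\end{equation}

\begin{thm}[Rubin]\label{thm:rubin}
Suppose that $\HH^1(T)$ is free of rank one over $\Lambda$, and that $z\in\HH^1(T)$ is the non-zero first layer of an Euler system. Then $\cha_\Lambda\HH^2_0(T)$ divides $\cha_\Lambda(\HH^1(T)/\Lambda z)$.
\end{thm}

This follows from \cite[Theorems 2.3.2 and 2.3.3]{Ru}, as $\HH^2_0(T)$ is a quotient of the module $X_\infty$ considered there. To check the hypothesis on the image, note that the image of $\rho$ contains a conjugate of $SL_2(\Zp)$ by (Im), $p\geq7$ and the main theorem of \cite{Ma}. This group is perfect, so some element of $G_{\Q^{\mathrm{ab}}}$ acts on $T$ by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

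\subsection{Kato's conjecture}
Let $f$ be a newform of weight $k\geq 2$ and $\overline{f}$ its dual form. We normalize $\rho_f$ so that its Sen weights are $0$ and $1-k$. We say that $f$ \emph{lifts} $\rb$ if $\rho_f$ is a deformation of $\rb$ as a representation of $G_\Sigma$. No condition is imposed on the power of $p$ in the level. We put $T_f=\rho_f^*(1-r)$ and $V_f=T_f[1/p]$. We write $L_\Sigma(f,s)$ for the $L$-function without the Euler factors $P_\ell(f,\ell^{-s})^{-1}$ at $\ell\in\Sigma$.

Let $\pm$ be the sign of $(-1)^r$, and let $\xi$ be a basis of the eigenspace $(\rho_f^*)^\pm$ of complex conjugation. Let $z_{f,\Sigma}(\xi)\in\HH^1(T_f)$ be Kato's zeta element attached to $\xi$, multiplied by the Euler factors at $\Sigma\setminus\{p\}$, twisted by $\chi^{-r}$ and corestricted to $\Q_\infty$.

\begin{thm}[Kato {\cite[Theorems 12.4 and 12.5]{Ka04}}]\label{thm:kato}\
\begin{enumerate}
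\item The module $\HH^2(T_f)$ is torsion. Its characteristic ideal divides that of $\HH^1(T_f)/\Lambda z_{f,\Sigma}(\xi)$ in $\Lambda[1/p]$.
\item Suppose $k>r$, so that $\Fil^0\DdR(V_f)$ is the line spanned by $\overline{f}$. The image $z\in H^1(G_\Sigma,V_f)$ of $z_{f,\Sigma}(\xi)$ satisfies
$$\exp^*(\loc z)=C_{f,p}\cdot\frac{L_\Sigma(f,r)}{(2\pi\sqrt{-1})^r\,\Omega_{f,\infty}}\cdot\overline{f}.$$
Here we write $\xi=C_{f,p}\,b$ with a rational Betti basis $b$, and $\Omega_{f,\infty}$ is the complex period attached to $b$.
\end{enumerate}
\end{thm}

\begin{conj}[Kato]\label{conj:kato}
We have $\cha_\Lambda\HH^2(T_f)=\cha_\Lambda(\HH^1(T_f)/\Lambda z_{f,\Sigma}(\xi))$.
\end{conj}

\begin{rem}\label{rem:known}
\begin{enumerate}
\item Kato states his theorem and his conjecture \cite[Conjecture 12.10]{Ka04} with the primitive zeta element and $\HH^2_0$. The Euler factor at $\ell$ generates $\cha_\Lambda\HH^2_\ell(T_f)$, so \eqref{eq:PT} gives the forms above. We use only the Teichm\"uller component determined by $r$.
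\item Fouquet--Wan \cite[Theorem 1.1]{FW} prove Kato's conjecture for forms on $\Gamma_0(N)$ with arbitrary reduction at $p$. Besides conditions implied by (Im) and (Loc), they assume that there is a prime $\ell\,\|\,N$, $\ell\neq p$, with $\dim\rb^{\,I_\ell}=1$ and $\rb^{\,G_{\Q_\ell}}=0$.
\end{enumerate}
\end{rem}

\section{Setting of Iwasawa theory for a family of arbitrary slope}

\subsection{Review of the universal deformation}
Let $\rho^u:G_\Sigma\to GL_2(R)$ be the universal deformation of $\rb$, and $\fX$ the rigid generic fiber of $\mathrm{Spf}\,R$. We put $\TT=(\rho^u)^*(1-r)$, and write $V_x$ for its specialization at $x\in\fX$. A newform $f$ lifting $\rb$ defines a \emph{classical point} $x_f\in\fX$. We call $x_f$ an \emph{arithmetic point} if the weight of $f$ is greater than $r$.

\begin{thm}\label{thm:def}\
\begin{enumerate}
\item The classical points are Zariski dense in $\mathrm{Spec}\,R[1/p]$. Every irreducible component of $\fX$ has dimension three. It contains a point $x_{g\otimes\phi}$, where $g$ has level prime to $p$ and $\phi$ has $p$-power conductor.
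\item The space $\fX$ is smooth at every classical point $x_f$. The group $H^1(G_\Sigma,\mathrm{ad}^0V_f)$ has dimension two, and none of its non-zero elements defines a de Rham deformation.
\end{enumerate}
\end{thm}

For (1), see B\"ockle \cite{Bo}, Emerton \cite{Em} and Allen \cite{Al19}. The statement (2) is the vanishing of the geometric adjoint Selmer group, proved under (Im) by Allen \cite{Al16}.

We fix an $R$-basis $\Xi$ of $((\rho^u)^*)^\pm$. The conditions (Im) and (Loc) imply the hypotheses of \cite[Theorem 1.1]{Na}. Twisting the classes constructed there by $\chi^{-r}$, we obtain the following.

\begin{thm}[Nakamura]\label{thm:nakamura}
There is an Euler system for $\TT$ whose first layer $\ZZ_\infty\in H^1(G_\Sigma,\TT\hot\Lambda^\sharp)$ specializes to $z_{f,\Sigma}(\Xi(x_f))$ at every classical point $x_f$.
\end{thm}

We denote by $\ZZ\in H^1(G_\Sigma,\TT)$ the image of $\ZZ_\infty$.

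\subsection{The Sen family}
By Sen's theory \cite{Se,BC}, the Sen polynomial $P(X)$ of $\rho^u$ has analytic coefficients on $\fX$.

\begin{defn}
Let $\overline{\fS}\subset\fX$ be the reduced zero locus of $P(0)$. For $x\in\overline{\fS}$, we write the Sen weights of $\rho_x$ as $0$ and $1-k(x)$. The \emph{Sen family} $\fS$ is the Zariski open subset of $\overline{\fS}$ where $k(x)\notin\{1,\dots,r\}$.
\end{defn}

All arithmetic points lie on $\fS$. For the relation of $\overline{\fS}$ with overconvergent eigenforms of possibly infinite slope, see Pan \cite{Pa}; we will not use it.

In the rest of this section we extend scalars to $\Cp$. We also regard $\Gamma$ as a subgroup of $G_\Sigma^{\mathrm{ab}}=\prod_{\ell\in\Sigma}\mathbb{Z}_\ell^\times$. Since $p$ is odd, every deformation is uniquely of the form $\rho_y\otimes\kappa$, where $\det\rho_y$ is trivial on $\Gamma$ and $\kappa$ is a character of $\Gamma$. Hence
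$$\fX=\fX_0\times\mathcal{W},$$
where $\fX_0$ is a surface and $\mathcal{W}$ is the disc of characters of $\Gamma$. The Sen polynomial of $\rho_y$ has the form $X^2-\Delta(y)$. The Sen weight of $\kappa$ is $w(\kappa)=\log\kappa(\gamma)/\log\chi(\gamma)$. Thus $P(0)=w(\kappa)^2-\Delta(y)$. We put
$$\fT=\{(y,s)\in\fX_0\times\mathbb{A}^1 \mid s^2=\Delta(y)\}^{\mathrm{red}},\qquad q:\overline{\fS}\to\fT,\quad (y,\kappa)\mapsto(y,w(\kappa)).$$
We have $k(x)=1-2s(q(x))$. The involution $\iota(y,s)=(y,-s)$ therefore exchanges the weights $k$ and $2-k$.

The map $q$ is a base change of the logarithm. So it is an \'etale covering, whose group $\mu_{p^\infty}$ acts by twisting by finite order characters of $\Gamma$. Over an affinoid, it is a disjoint union of finite \'etale coverings permuted transitively by $\mu_{p^\infty}$.

We call $(y,s)\in\fT$ \emph{good} if $\fX_0$ is smooth at $y$ and $s\neq0$. At a good point, $\fT$ is smooth, so only one irreducible component passes through it. By Theorem \ref{thm:def} (2), the image of a classical point is good. In particular, the equation $P(0)=0$ defines a smooth surface near every classical point.

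\subsection{Review of the eigencurve}
Let $E$ be the normalization of an irreducible component of a cuspidal eigencurve, with tame level supported in $\Sigma$ and residual representation $\rb\otimes\omega^j$. We simply call $E$ an \emph{eigencomponent}. For $e\in E$, the representation $\rho_e\otimes\omega^{-j}$ is a point $(y_e,\kappa_e)$ of $\overline{\fS}$. Composing with $q$, we obtain a morphism $\tau:E\to\fT$. We use the following facts.
\begin{enumerate}
\item[(E1)] The weight map on $E$ is open, and it misses at most finitely many points of a weight disc. The slope is locally constant. A point of weight $k\geq2$, with any finite order character and slope $<k-1$, is classical. Classical points of arbitrarily large weight are Zariski dense in $E$ \cite{CM,Co96,Co97}.
\item[(E2)] If $e$ has weight $2-k$ for an integer $k\geq2$, then $\theta^{k-1}e$ is a point of the eigencurve of weight $k$ \cite{Co96}. Its representation is $\rho_e\otimes\chi^{1-k}$, so $\tau(\theta^{k-1}e)=\iota\tau(e)$.
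\item[(E3)] Let $e$ be classical of weight two and slope $h$, with a character whose $p$-part is $\epsilon\neq1$. By Atkin--Lehner theory, there is a classical point $e'$ of the same tame level, of weight two and slope $1-h$, with $p$-part $\epsilon^{-1}$. The representation $\rho_{e'}$ is a twist of $\rho_e$ by a character of $p$-power conductor, so $\tau(e')=\tau(e)$.
\item[(E4)] Let $u$ be the usual coordinate on the weight discs. Over annuli near the boundary, the normalized eigencurve is a disjoint union of connected pieces, each finite and surjective over an annulus. On each piece the slope is a constant multiple of $v_p(u)$. The number of pieces with a given constant is at most a number $C$ depending only on $p$ and the tame level.
\end{enumerate}
The fact (E4) is a consequence of the halo theorem of Liu--Wan--Xiao \cite{LWX}, in the form proved for modular curves by Diao--Yao \cite{DY}. It is used only in Theorem \ref{thm:twist}.

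\subsection{Components of the Sen family}
\begin{lemma}\label{lem:eigen}
Every irreducible component $\fT'$ of $\fT$ contains $\tau(E)$ for some eigencomponent $E$.
\end{lemma}

\begin{proof}
The union $\fT'\cup\iota\fT'$ is the inverse image of a component of $\fX_0$. By Theorem \ref{thm:def} (1), it contains $\tau(e)$ for a classical point $e$ of some $E$. As $\tau(e)$ is good, $\tau(E)$ lies in $\fT'$ or in $\iota\fT'$.

Suppose that it lies in $\iota\fT'$. By (E1), there is a point $e'$ near $e$, of weight $2-k$ with $k\geq2$, such that $\tau(e')$ is good. By (E2), $\tau(\theta^{k-1}e')$ is a good point of $\fT'$. An eigencomponent through $\theta^{k-1}e'$ is then mapped into $\fT'$.
\end{proof}

The next lemma is an application of the infinite fern of Gouv\^ea--Mazur \cite{GM}.

\begin{lemma}\label{lem:dense}
For any $k_0$, the arithmetic points of weight $>k_0$ are Zariski dense in $\overline{\fS}$.
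\end{lemma}

\begin{proof}
This set of points is stable under $\mu_{p^\infty}$. Its closure is therefore the inverse image of a closed subset $Z\subset\fT$. By (E1), $Z$ contains $\tau(E)$ for every $E$. Take $\fT'$ and $E$ as in Lemma \ref{lem:eigen}, and suppose that $Z'=Z\cap\fT'$ has dimension one.

Choose a convergent sequence of classical points $e_i\in E$, of weights $k_i\to\infty$, with trivial character at $p$ and constant slope $h$. The singular points of $Z'$ are discrete, so we can fix a large $i$ such that $Z'$ is smooth at $\tau(e_i)$. Then $\tau:E\to Z'$ is open at $e_i$. The form $e_i$ is $p$-old, and its other stabilization $e_i'$ has slope $k_i-1-h\neq h$. An eigencomponent through $e'_i$ is also mapped into $Z'$.

Near $e'_i$, choose a classical point $e'$ of weight $k'>k_i$, with trivial character at $p$ and slope $k_i-1-h$. Then $\tau(e')=\tau(e)$ for a point $e\in E$ near $e_i$. The point $e$ has weight $k'$ and slope $h$. So $e$ and $e'$ are stabilizations of the same newform of weight $k'$. Their slopes are distinct and their sum is not $k'-1$, which is absurd. Hence $Z'=\fT'$.
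\end{proof}

\begin{thm}\label{thm:twist}
For every irreducible component $\fT'$ of $\fT$, the space $q^{-1}(\fT')$ is irreducible. Consequently, each component of $\fX$ contains at most two components of $\fS$, and each of them is stable under twisting by all finite order characters of $\Gamma$.
\end{thm}

\begin{proof}
Let $\widetilde{\fT}$ be the normalization of $\fT'$. It suffices to show that the pullback of the covering $q$ to $\widetilde{\fT}$ is connected. The group $\mu_{p^\infty}$ permutes its connected components transitively. If there is more than one, the stabilizer of a component is a proper subgroup, hence a finite group $\mu_n$. The function $\kappa(\gamma)^n$ on this component descends to an analytic function $F$ on $\widetilde{\fT}$ such that
$$|F-1|<1,\qquad \log F=n\,s\log\chi(\gamma).$$

Let $E$ be any eigencomponent with $\tau(E)\subset\fT'$. The map $\tau$ lifts to $\widetilde{\fT}$, because its image contains good points. The function $F(\tau(e))\kappa_e(\gamma)^{-n}$ on $E$ has logarithm zero. It is therefore a constant root of unity $\zeta_E$:
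\begin{equation}\label{eq:zeta}
F(\tau(e))=\zeta_E\,\kappa_e(\gamma)^n\qquad(e\in E).
\end{equation}

Fix such an $E$ by Lemma \ref{lem:eigen}, and fix one piece of $E$ as in (E4). Let $m$ be large. For each primitive $p^m$-th root of unity $\eta$, this piece has a point $e_\eta$ of weight two with $\kappa_{e_\eta}(\gamma)=\eta\,\chi(\gamma)^{-1/2}$. All the $e_\eta$ have the same slope $h<1$, so they are classical.

Let $e'_\eta$ be given by (E3), and let $E'_\eta$ be an eigencomponent through it. Since $\tau(e'_\eta)=\tau(e_\eta)$ is good, we have $\tau(E'_\eta)\subset\fT'$. We also have $\kappa_{e'_\eta}(\gamma)=\eta^{-1}\chi(\gamma)^{-1/2}$. Thus \eqref{eq:zeta} gives
$$\zeta_{E'_\eta}=\zeta_E\,\eta^{2n}.$$
It follows that there are at least $(p-1)p^{m-1}/n$ different eigencomponents $E'_\eta$. But the points $e'_\eta$ all have the slope $1-h$ and the same value of $v_p(u)$. By (E4), they lie on at most $C$ eigencomponents. This is a contradiction for large $m$.
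\end{proof}

\section{Iwasawa Main Conjecture without $p$-adic $L$-function in families}

We compare $\ZZ_\infty$ with a class defined by linear algebra. The idea that Kato's conjecture propagates over the deformation space with no hypothesis on $\mu$-invariants is due to Fouquet--Wan \cite{FW}. We give a proof of the form which we need.

Since $H^0(G_\Sigma,\overline{T})=0$ and $\rb$ is odd, the cohomology of $\TT\hot\Lambda^\sharp$ over $G_\Sigma$ is computed by a complex of free $R[[\Gamma]]$-modules
$$d:P^1_\infty\longrightarrow P^2_\infty,\qquad \mathrm{rank}\,P^1_\infty=\mathrm{rank}\,P^2_\infty+1,$$
compatibly with base change. We fix bases. Let $\mathcal{M}_\infty\in P^1_\infty$ be the vector of signed maximal minors of $d$. Both $\ZZ_\infty$ and $\mathcal{M}_\infty$ lie in $\mathrm{Ker}(d)$.

\begin{prop}\label{prop:defect}
Let $B$ be the normalization of $R/\mathfrak{q}$, where $\mathfrak{q}\not\ni p$ is a minimal prime. There is an element $a\in B[[\Gamma]]$ such that
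$$\ZZ_\infty=a\,\mathcal{M}_\infty\quad\text{over }B[[\Gamma]].$$
For any classical point $x_f$ of $B$, the element $a$ is a unit if and only if Conjecture \ref{conj:kato} holds for $f$.
\end{prop}

\begin{proof}
Consider a specialization $x:B\to\OO'$. The vector $\mathcal{M}_\infty(x)$ is non-zero if and only if $\HH^2(T_x)$ is torsion. In this case the greatest common divisor $g$ of its coordinates generates $\cha_\Lambda\HH^2(T_x)$, and $\HH^1(T_x)$ is free with basis $\mathcal{M}_\infty(x)/g$. If we write $\ZZ_\infty(x)=a_x\mathcal{M}_\infty(x)$ with $a_x\in\mathrm{Frac}(\Lambda)$, then either $a_x=0$ or
\begin{equation}\label{eq:defect}
\cha_\Lambda\bigl(\HH^1(T_x)/\Lambda\ZZ_\infty(x)\bigr)=a_x\cdot\cha_\Lambda\HH^2(T_x).
\end{equation}

By Theorem \ref{thm:kato} (1), $\mathcal{M}_\infty$ is non-zero over $B[[\Gamma]]=B[[X]]$. Hence $\ZZ_\infty=a\mathcal{M}_\infty$ for some $a$ in the field of fractions. Let $c\in B$ be the lowest non-zero coefficient of a non-zero coordinate of $\mathcal{M}_\infty$. Then $a\in B[1/c]((X))$, and $a$ specializes to $a_x$ whenever $c(x)\neq0$.

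For $\ell\in\Sigma\setminus\{p\}$, choose a lift $\varphi_\ell$ of Frobenius, and put
$$b=\prod_{\ell}\det\bigl(\varphi_\ell-1\ \big|\ (\TT\hot\Lambda^\sharp)(-1)\bigr)\in B[[X]].$$
The image of $\varphi_\ell$ in $\Gamma$ is non-trivial, so $b$ is non-zero modulo the maximal ideal of $B$. By local duality, $\HH^2_\ell(T_x)$ is a quotient of the cokernel of $\varphi_\ell-1$. Therefore $\prod_\ell\cha_\Lambda\HH^2_\ell(T_x)$ divides $b_x$. By \eqref{eq:PT}, \eqref{eq:defect} and Theorem \ref{thm:rubin}, we obtain
$$a_xb_x\in\OO'[[X]]\qquad\text{for every $x$ with }c(x)\neq0,$$
whether $x$ is classical or not.

Thus the coefficients of $ab$ of negative degree vanish, and the others are bounded by $1$ outside the zero locus of $c$. The ring $B$ is normal. By the Riemann extension theorem \cite{Lu} and \cite[Proposition 7.3.6]{dJ}, these coefficients lie in $B$. So $ab\in B[[X]]$.

By Weierstrass division, $ab=a'b+b'$, where $a'\in B[[X]]$ and $b'$ is a polynomial of degree less than the Weierstrass degree of $b$. Let $x$ be classical with $c(x)\neq0$. Theorem \ref{thm:kato} (1) and \eqref{eq:defect} give $a_x\in\Lambda[1/p]$, hence $b'_x=0$. Such points are Zariski dense in $\mathrm{Spec}\,B$, so $b'=0$ and $a=a'\in B[[X]]$.

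Now $a$ specializes to $a_x$ at every classical point $x$. The homomorphism $B[[X]]\to\OO'[[X]]$ is local, so the last assertion follows from \eqref{eq:defect}.
\end{proof}

\section{Coleman map for the Sen family}

We first recall a consequence of Sen's theory. All cohomology groups in the lemma are continuous cohomology groups of $G_{\Qp}$.

\begin{lemma}\label{lem:sen}
Let $W$ be a representation of $G_{\Qp}$ which is free of rank two over an affinoid algebra $A$, and let $Q(X)$ be its Sen polynomial.
\begin{enumerate}
\item If $Q(0)\in A^\times$, then $H^i(W\hot\Cp)=0$ for all $i$.
\item If $Q(X)=X(X-h)$ with $h\in A^\times$, then $H^0(W\hot\Cp)$ is an invertible $A$-module whose formation commutes with base change. The cup product with $\log\chi$ identifies it with $H^1(W\hot\Cp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $n$, the Sen module $D$ of $W$ is a finite projective module over $A\otimes\Qp(\mu_{p^n})$ with a semilinear action of $G_{\mathrm{cyc}}=\mathrm{Gal}(\Qp(\mu_{p^\infty})/\Qp)$. It commutes with base change, and $H^i(G_{\mathrm{cyc}},D)=H^i(W\hot\Cp)$ (see \cite{Se,BC,Be}). An element $\sigma\neq1$ close to $1$ acts by $\exp(\Theta\log\chi(\sigma))$, where $\Theta$ is the Sen operator. Hence $\sigma-1$ is the product of $\Theta$ and an automorphism. This proves (1).

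In the case (2), we have $D=\mathrm{Ker}(\Theta)\oplus\mathrm{Ker}(\Theta-h)$. The second summand has no cohomology. The first has rank one, and an open subgroup of $G_{\mathrm{cyc}}$ acts trivially on it. After enlarging $n$, Galois descent identifies it with $D^{G_{\mathrm{cyc}}}\otimes\Qp(\mu_{p^n})$. This proves (2).
\end{proof}

By (Loc), the module $H^1(\Qp,\TT)$ is free of rank two over $R$ and commutes with base change. The other local cohomology groups vanish. Let $t\in\Bp$ be Fontaine's element.

\begin{thm}\label{thm:col}
There are a line bundle $\DD$ on $\fS$ and an $\OO_\fS$-linear map
$$\Col:H^1(\Qp,\TT)\otimes_R\OO_\fS\longrightarrow\DD$$
with the following properties.
\begin{enumerate}
\item For every morphism $\mathrm{Sp}\,A\to\fS$, put $V_A=\TT\otimes_RA$. Then the pullback of $\Col$ is the natural map
$$H^1(\Qp,V_A)\longrightarrow H^1(\Qp,V_A\hot\Bp/t^r).$$
\item At an arithmetic point $x_f$, the fiber of $\DD$ is $\Fil^0\DdR(V_f)$ and the fiber of $\Col$ is $\exp^*$.
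\end{enumerate}
\end{thm}

\begin{proof}
The graded pieces of $V_A\hot\Bp/t^r$ are $V_A(i)\hot\Cp$ for $0\leq i\leq r-1$. The Sen weights of $V_A(i)$ are $1-r+i$ and $k-r+i$, where $k\in A$ is the weight function. The second is a unit by the definition of $\fS$. The first is a unit unless $i=r-1$, in which case it is zero. By Lemma \ref{lem:sen}, the modules $\DD(A)=H^0(\Qp,V_A(r-1)\hot\Cp)$ define a line bundle, and we have functorial isomorphisms
$$\DD(A)=H^0(\Qp,V_A\hot\Bp/t^r)\xrightarrow[\ \sim\ ]{\cup\log\chi}H^1(\Qp,V_A\hot\Bp/t^r).$$
We define $\Col$ by (1).

At $x_f$, the graded pieces of $V_f\otimes t^r\Bp$ have positive Sen weights. We may therefore replace $\Bp/t^r$ by $\Bp$ in the line above. The resulting map $H^1(\Qp,V_f)\to\Fil^0\DdR(V_f)$ is $\exp^*$, by Kato's description \cite[Ch.~II, \S1.2]{Ka93}.
\end{proof}

\section{Application to Two-variable Iwasawa Main Conjecture}

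\subsection{Two-variable $p$-adic $L$-function on the Sen family}

\begin{thm}\label{thm:L}
There is a unique section $L_p(\Xi)$ of $\DD$ over $\fS$ such that
\begin{equation}\label{eq:interp}
L_p(\Xi)(x_f)=C_{f,p}\cdot\frac{L_\Sigma(f,r)}{(2\pi\sqrt{-1})^r\,\Omega_{f,\infty}}\cdot\overline{f}
\end{equation}
at every arithmetic point $x_f$, where $C_{f,p}$ is the $p$-adic period attached to $\Xi(x_f)$. It does not vanish identically on any irreducible component of $\fS$.
\end{thm}

\begin{proof}
Put $L_p(\Xi)=\Col(\loc\ZZ)$. The formula follows from Theorem \ref{thm:kato} (2), Theorem \ref{thm:nakamura} and Theorem \ref{thm:col} (2). The uniqueness follows from Lemma \ref{lem:dense}.

By the same lemma, each component contains a point $x_f$ of weight $k>2r+2$. The Euler product of $L(\overline{f},s)$ converges at $s=k-r$, so $L(f,r)\neq0$ by the functional equation. The reciprocal roots of $P_\ell(f,\cdot)$ have absolute value at least $\ell^{k/2-1}>\ell^r$. Hence $L_\Sigma(f,r)\neq0$.
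\end{proof}

\begin{rem}
\begin{enumerate}
\item The vector $\Xi(x_f)$ is a basis of the lattice $(\rho_f^*)^\pm$. So $C_{f,p}$ is a $p$-adic unit when the complex period is normalized by this lattice.
\item Away from the weights $1,\dots,r$, a Coleman family lifting $\rb$ and its twists by finite order characters $\phi$ of $\Gamma$ map to curves on $\fS$. On these curves, \eqref{eq:interp} interpolates the same values as the function of \cite{Oc} does at the characters $\chi^r\phi^{-1}$, up to local factors and the choice of periods.
\end{enumerate}
\end{rem}

\subsection{Two-variable Iwasawa Main Conjecture on the Sen family}
For $x\in\fS$, we define the Selmer group by
$$\Sel(V_x)=\mathrm{Ker}\bigl[H^1(G_\Sigma,V_x)\longrightarrow H^1(\Qp,V_x\otimes\Bp/t^r)\bigr].$$

Let $d:P^1\to P^2$ and $\mathcal{M}\in P^1$ be obtained from $P^\bullet_\infty$ and $\mathcal{M}_\infty$ by setting $\gamma=1$. This complex computes the cohomology of $\TT$. The localization at $p$ is represented by a map $\lambda:P^1\to H^1(\Qp,\TT)$, which is unique up to maps factoring through $d$.

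\begin{defn}
The \emph{Selmer sheaf} $\mathcal{X}$ is the cokernel of
$$\Phi=(d,\Col\circ\lambda):P^1\otimes_R\OO_\fS\longrightarrow(P^2\otimes_R\OO_\fS)\oplus\DD .$$
\end{defn}

Thus $\mathcal{X}$ is the second cohomology sheaf of the Selmer complex for the local condition above. Up to isomorphism it is independent of the choices. It plays the role of the Pontryagin dual of the Selmer group of a Hida family.

\begin{thm}\label{thm:selmer}
The sheaf $\mathcal{X}$ is torsion on every irreducible component of $\fS$. Its fiber at any $x\in\fS$ has the same dimension as $\Sel(V_x)$. If $x_f$ is arithmetic and $P_\ell(f,\ell^{-r})\neq0$ for all $\ell\in\Sigma$, then $\Sel(V_f)$ is the Bloch--Kato Selmer group $H^1_f(\Q,V_f)$. The last condition holds whenever $k\leq2r$.
\end{thm}

Let $Y$ be the normalization of an irreducible component of $\fS$. By Lemma \ref{lem:dense}, this component meets the smooth locus of $\fX$. Hence it lies in a unique component of $\fX$, and $Y$ maps to the generic fiber of the corresponding ring $B$ of Proposition \ref{prop:defect}. We denote by $\cha_Y(\mathcal{X})$ the divisorial ideal of $\OO_Y$ attached to the pullback of $\mathcal{X}$. We denote by $(L_p(\Xi))$ the ideal defined by the section $L_p(\Xi)$.

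\begin{thm}\label{thm:IMC}
We have $(L_p(\Xi))=a_0\cdot\cha_Y(\mathcal{X})$ for an element $a_0\in B$. In particular,
$$(L_p(\Xi))\subset\cha_Y(\mathcal{X}).$$
If Conjecture \ref{conj:kato} holds at one classical point of $B$, then $a_0$ is a unit and
$$(L_p(\Xi))=\cha_Y(\mathcal{X}).$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:selmer} and Theorem \ref{thm:IMC}]
The source and the target of $\Phi$ have the same rank. Expanding the determinant along the last row, we find $\det\Phi=\pm\Col(\lambda(\mathcal{M}))$. Let $a_0\in B$ be the value at $\gamma=1$ of the element $a$ of Proposition \ref{prop:defect}. Then $\ZZ=a_0\mathcal{M}$ over $B$, and so
\begin{equation}\label{eq:det}
L_p(\Xi)=\pm a_0\det\Phi\qquad\text{on }Y.
\end{equation}
By Theorem \ref{thm:L}, $\det\Phi$ is non-zero on $Y$. Hence $\mathcal{X}$ is torsion and $\det\Phi$ generates $\cha_Y(\mathcal{X})$. Theorem \ref{thm:IMC} now follows from Proposition \ref{prop:defect}.

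By Theorem \ref{thm:col} (1), the kernel of the fiber $\Phi_x$ is $\Sel(V_x)$. Its cokernel is the fiber of $\mathcal{X}$, and the two have the same dimension.

At an arithmetic point, the local condition at $p$ is $\mathrm{Ker}(\exp^*)=H^1_g(\Qp,V_f)$. We have $V_f^*(1)=\rho_f(r)[1/p]$. By \cite[\S3]{BK}, the codimension of $H^1_f$ in $H^1_g$ at $p$ is $\dim D_{\mathrm{crys}}(V_f^*(1))^{\varphi=1}$. The codimension of $H^1_f$ in $H^1$ at $\ell\neq p$ is $\dim H^0(\Q_\ell,V_f^*(1))$. These numbers vanish when the corresponding $P_\ell(f,\ell^{-r})$ is non-zero. Finally, the reciprocal roots of $P_\ell(f,\cdot)$ have absolute value at most $\ell^{(k-1)/2}$, which is less than $\ell^r$ if $k\leq2r$.
\end{proof}

\subsection{Order of vanishing at a central point}
Let $f$ be a newform of weight $k=2r$ and trivial character lifting $\rb$. Put $x=x_f$ and $V=V_f$, and let $K$ be the coefficient field. Then $\det V=\chi$, so $V\cong V^*(1)$. The last paragraph of the preceding proof shows that
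\begin{equation}\label{eq:local}
D_{\mathrm{crys}}(V)^{\varphi=1}=0,\qquad H^i(\Q_\ell,V)=0\quad(\ell\neq p,\ i\geq0).
\end{equation}
In particular, the Bloch--Kato exponential is an isomorphism from $\DdR(V)/\Fil^0$ onto $H^1_f(\Qp,V)=\mathrm{Ker}(\exp^*)$. We denote its inverse by $\log$.

The surface $\fS$ is smooth at $x$, so the order $\ord_x$ of a section of $\DD$ is defined. The tangent plane of $\fS$ and $H^1(G_\Sigma,\mathrm{ad}^0V)$ are two planes in the three-dimensional tangent space of $\fX$. We fix a non-zero vector $v$ in their intersection. It defines a deformation $\widetilde{V}$ of $V$ over $K[\varepsilon]$, where $\varepsilon^2=0$. It has determinant $\chi$, and its Sen weights are exactly $1-r$ and $r$.

Put $B_e=B_{\mathrm{crys}}^{\varphi=1}$. The fundamental exact sequence gives
$$0\longrightarrow\Qp\longrightarrow\Fil^{-r}B_e\longrightarrow t^{-r}\Bp/\Bp\longrightarrow0 ,$$
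and hence a connecting map
$$\delta:\widetilde{D}:=H^0(\Qp,\widetilde{V}\otimes t^{-r}\Bp/\Bp)\longrightarrow H^1(\Qp,\widetilde{V}).$$
By Lemma \ref{lem:sen}, $\widetilde{D}=H^0(\Qp,\widetilde{V}(-r)\otimes\Cp)$ is free of rank one over $K[\varepsilon]$, with reduction $\DdR(V)/\Fil^0$. The reduction of $\delta$ is $\exp$. Since $\exp^*\circ\exp=0$, we can write
$$\Col\circ\delta=\varepsilon N_v,\qquad N_v:\DdR(V)/\Fil^0\longrightarrow\Fil^0\DdR(V).$$

\begin{lemma}\label{lem:N}
The map $N_v$ is non-zero.
\end{lemma}

\begin{proof}
The sequence above maps to the sequence
$$0\longrightarrow\Bp/t^r\longrightarrow t^{-r}\Bp/t^r\Bp\longrightarrow t^{-r}\Bp/\Bp\longrightarrow0.$$
By Theorem \ref{thm:col} (1), $\Col\circ\delta$ is the connecting map of the latter sequence tensored with $\widetilde{V}$. Suppose that it vanishes. Then $H^0(\Qp,\widetilde{V}\otimes t^{-r}\Bp/t^r\Bp)$ has dimension four over $K$. For $i\geq r$, the module $\widetilde{V}(i)\otimes\Cp$ has no cohomology. So these invariants lift to $\widetilde{V}\otimes t^{-r}\Bp$, and $\widetilde{V}$ is de Rham. This contradicts Theorem \ref{thm:def} (2).
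\end{proof}

The formula in (2) below is an analogue of Perrin-Riou's formula \cite{PR} for the cyclotomic derivative. Its proof uses the isotropy of global classes for the symmetric local pairing, a structure which is also central in the work of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}.

\begin{thm}\label{thm:order}\
\begin{enumerate}
\item We have $\ord_xL_p(\Xi)\geq\dim_KH^1_f(\Q,V)$. The order is zero if and only if $L(f,r)\neq0$.
\item Suppose that $L(f,r)=0$ and $\loc\ZZ(x)\neq0$. Then the derivative of $L_p(\Xi)$ along $v$ is
$$d_vL_p(\Xi)=\tfrac12\,N_v\bigl(\log\loc\ZZ(x)\bigr)\neq0 .$$
In particular, $\ord_xL_p(\Xi)=1$.
\item Suppose that $H^1_f(\Q,V)$ has dimension one and injects into $H^1(\Qp,V)$. Suppose also that Conjecture \ref{conj:kato} holds at one classical point of the component of $\fX$ through $x$. Then $\ord_xL_p(\Xi)=1$.
\end{enumerate}
\end{thm}

\begin{proof}
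(1) If a square matrix has corank $n$ at $x$, its determinant vanishes to order at least $n$ there. The inequality therefore follows from \eqref{eq:det} and Theorem \ref{thm:selmer}. The second assertion follows from \eqref{eq:interp}.

(2) The module $H=H^1(\Qp,\widetilde{V})$ is free of rank two over $K[\varepsilon]$. The alternating form $\widetilde{V}\times\widetilde{V}\to K[\varepsilon](1)$ induces on it a perfect symmetric pairing $\langle\ ,\ \rangle$. The map $\Col$ sends $H$ onto a free module of rank one, because $\exp^*$ is dual to the injective map $\exp$.

Let $z\in H$ be the localization of the specialization of $\ZZ$ to $K[\varepsilon]$. By \eqref{eq:local}, $H^1(\Q_\ell,\widetilde{V})=0$ for $\ell\neq p$. Global reciprocity thus gives
\begin{equation}\label{eq:isotropic}
\langle z,z\rangle=0 .
\end{equation}
Since $L(f,r)=0$, the reduction of $z$ is $\exp(e_0)$ with $e_0=\log\loc\ZZ(x)\neq0$. Choose a lift $e\in\widetilde{D}$ of $e_0$, and write $z=\delta(e)+\varepsilon y$ with $y\in H$.

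For $y'\in H$, the class $\delta(e)\cup y'$ is, up to sign, the image of $e\cup y'$ under a connecting map. Since $e$ is killed by $t^r$, the product $e\cup y'$ depends only on the image of $y'$ in $H^1(\Qp,\widetilde{V}\otimes\Bp/t^r)$. It follows that
$$\langle\delta(e),y'\rangle=\nu(\Col(y'))$$
for a $K[\varepsilon]$-linear form $\nu$ on the target of $\Col$. The pairing is perfect and $\delta(e)\not\equiv0\pmod\varepsilon$. So $\nu$ is surjective, hence bijective. Now \eqref{eq:isotropic} reads
$$0=\langle\delta(e),\delta(e)\rangle+2\langle\delta(e),\varepsilon y\rangle=\nu\bigl(\Col(\delta(e))+2\,\Col(\varepsilon y)\bigr).$$
Therefore
$$\Col(z)=\Col(\delta(e))+\Col(\varepsilon y)=\tfrac12\Col(\delta(e))=\tfrac12\,\varepsilon N_v(e_0).$$
The left-hand side is $\varepsilon\,d_vL_p(\Xi)$. We conclude by Lemma \ref{lem:N}.

(3) By (1), we have $L(f,r)=0$. A class in $H^1(G_\Sigma,V)$ which is locally trivial at $\Sigma$ lies in $H^1_f(\Q,V)$, so it is zero by assumption. All the local groups $H^2(\Q_\ell,V)$ vanish. Poitou--Tate duality gives $H^2(G_\Sigma,V)=0$. Hence $H^1(G_\Sigma,V)$ is the line spanned by $\mathcal{M}(x)$, and this line is $H^1_f(\Q,V)$. By Proposition \ref{prop:defect}, $a_0$ is a unit. Thus $\ZZ(x)=a_0(x)\mathcal{M}(x)$ has non-zero localization at $p$, and (2) applies.
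\end{proof}

\begin{cor}\label{cor:elliptic}
Let $A$ be an elliptic curve over $\Q$ with newform $f$, and let $p\geq7$. Suppose that $\rb=\overline{\rho}_f$ satisfies {\rm(Im)} and {\rm(Loc)} with $r=1$. The reduction of $A$ at $p$ is otherwise arbitrary. Then
$$\ord_{x_f}L_p(\Xi)\geq\mathrm{corank}_{\Zp}\Sel_{p^\infty}(A/\Q)\geq\mathrm{rank}\,A(\Q).$$
These are equalities if $L(A,1)\neq0$. They are also equalities if $\ord_{s=1}L(A,s)=1$ and Conjecture \ref{conj:kato} holds for $f$, for example under the hypothesis of Remark \ref{rem:known} {\rm(2)}.
\end{cor}

\begin{proof}
We have $V_f=V_pA$, and the first two assertions are Theorem \ref{thm:order} (1). In analytic rank one, the theorems of Gross--Zagier and Kolyvagin show that $H^1_f(\Q,V_pA)=A(\Q)\otimes\Qp$ is a line. A point of infinite order has non-zero image in $A(\Qp)\hot\Qp$. So Theorem \ref{thm:order} (3) applies.
\end{proof}

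\end{document}
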